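\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Conj}[Thm]{Conjecture}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Hy}{\mathbb H}
\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathbf P}
\newcommand{\EE}{\mathbf E}
\newcommand{\SL}{\mathrm{SL}_2}
\newcommand{\Nm}{\mathrm N}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fe}{\mathfrak e}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[A local--global principle for traces]{A local--global principle for the length spectra of an infinite class of non-arithmetic Fuchsian lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
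The periodic orbits of the continued fraction maps of a triangle group give closed geodesics, whose lengths are determined by traces in the group. We ask which algebraic integers are traces when the group is not arithmetic. For the triangle groups of signatures $(3,4,\infty)$ and $(3,5,\infty)$, the first two non-arithmetic groups of the family studied by Calta, Kraaikamp and Schmidt, we prove that congruences are almost the only obstruction. Among the integers $t$ of the trace field with $|t|\le N$ and Galois conjugate $|t'|\le N^{1/5}$, almost every one that is a trace to every modulus is a trace.

The theorem holds for every cusped lattice over a real quadratic field that has a modular embedding of Lyapunov exponent at most $1/5$. There are such lattices over every real quadratic field. The proof combines the circle method with a lower bound, obtained from the modular embedding, for the number of group elements whose conjugate is bounded.
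\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Rosen \cite{R} introduced his continued fractions in 1954 as a means of deciding which matrices belong to a Hecke triangle group. Calta and Schmidt \cite{CS} later attached continued fractions to the triangle groups $G_n$ of signature $(3,n,\infty)$. For the deformations $T_{n,\alpha}$ of these maps, Calta, Kraaikamp and Schmidt \cite{CKS} have determined natural extensions and proved ergodicity and the continuity of entropy.

The arithmetic of these groups is far less understood than the metric theory of their maps. Finite expansions correspond to cusps. These have been determined when the trace field is quadratic \cite{L,Mc2,P}; see \cite{Wi} for the difficulties in higher degree. Periodic expansions give hyperbolic elements, and the basic invariant of such an element is its trace $t$. A periodic orbit with trace $t$ has multiplier $e^{\ell}$, where $2\cosh(\ell/2)=|t|$, and $\ell$ is the length of the corresponding closed geodesic.

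What is known about the traces of non-arithmetic lattices mainly concerns their number. Work on conjectures of Sarnak and Schmutz \cite{S,GL,H} shows that a cusped non-arithmetic lattice has more traces than an arithmetic one. Bogomolny and Schmit \cite{BS} predicted, from the growth of Galois conjugates, that the lengths for Hecke groups nevertheless have exponentially large multiplicities. Results of this kind for quadratic trace fields are proved in \cite{BCDT}.

Such a lattice is a thin subgroup of a Hilbert modular group, so one can ask for a local--global principle in the sense of Bourgain and Kontorovich \cite{BK1,BK2}. For traces, Kontorovich and Zhang \cite{KZ1} proved a density one principle for Zariski dense subgroups of $\SL(\mathbb Z)$ that contain a parabolic element. That is the closest precedent for our theorem. In \cite{KZ2} they treat by sieve methods one integer-valued linear form on the $(2,5,\infty)$ triangle group. They explain there that thinness and the lack of a known expansion property kept them from applying the circle method. To our knowledge, no local--global theorem for traces has been proved for a non-arithmetic lattice.

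\subsection{Main results}
Let $F\subset\R$ be a real quadratic field, with ring of integers $\OO$ and conjugation $x\mapsto x'$. Let $\Gamma<\SL(\OO)$ be a lattice in $\SL(\R)$ that contains a matrix
\[
A=\begin{pmatrix}1&w\\0&1\end{pmatrix},\qquad w\ne0 .
\]
We assume that $\Gamma$ has a \emph{modular embedding}. This is a non-constant holomorphic or antiholomorphic map $f:\Hy\to\Hy$ with $f(\gamma z)=\gamma'f(z)$ for all $\gamma\in\Gamma$. Let $\|df\|$ be its hyperbolic derivative, and let $\lambda$ be the mean of $\|df\|^2$ over $\Gamma\backslash\Hy$. The number $\lambda$ is the Lyapunov exponent of the conjugate representation, as in \cite{BM}. An integer $t\in\OO$ is \emph{admissible} if, for every $q\ge1$, it is congruent modulo $q$ to the trace of an element of $\Gamma$.

\begin{Thm}\label{t:main}
Suppose that $\lambda\le1/5$, and fix $\theta$ with $1/10\le\theta\le1/5$. The admissible integers form a nonempty finite union of residue classes of $\OO$. As $N\to\infty$, all but $o(N^{1+\theta})$ of the admissible $t$ with
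\[
|t|\le N,\qquad |t'|\le N^{\theta}
\]
are traces of primitive hyperbolic elements of $\Gamma$.
\end{Thm}

The region contains $\asymp N^{1+\theta}$ admissible integers, so the exceptions have density zero. Some restriction on $t'$ is necessary. By the prime geodesic theorem there are only $o(N^2)$ traces up to $N$, and hence the conclusion is false for $\theta=1$.

\begin{Cor}\label{c:triangle}
The conclusion of Theorem~\ref{t:main} holds for $G_4$, for $G_5$, and for the subgroup of signature $(6,\infty,\infty)$ of the Hecke group $(2,12,\infty)$. Each of the three orbifolds has $\gg e^{3\ell/5}$ distinct lengths of closed geodesics up to $\ell$.
\end{Cor}

For an arithmetic group the corresponding count is $\ll e^{\ell/2}$.

\begin{Cor}\label{c:prym}
For every real quadratic field $F$ there is a translation surface of genus four with the following property. A positive proportion of the $t\in\OO$ with $2<t\le N$ and $|t'|\le N^{1/5}$ are of the form $x+1/x$, where $x$ is the stretch factor of an affine pseudo-Anosov map of that surface.
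\end{Cor}

The modular embedding enters the proof only through the next result. It shows that $\Gamma$ is not very thin among the matrices whose conjugate is bounded. For the whole of $\SL(\OO)$, the series below has abscissa of convergence $1$.

\begin{Prop}\label{p:growth}
Suppose that $\lambda<1$ and $\frac12<s<\frac12(1+\sqrt{1-\lambda})$. Then there is a compact set $\mathcal K\subset\SL(\R)$ such that
\[
\sum_{\gamma\in\Gamma,\ \gamma'\in\mathcal K}\|\gamma\|^{-2s}=\infty .
\]
\end{Prop}

\noindent
{\bf Conventions.} The letter $\eps$ in an exponent denotes an arbitrarily small positive number, which may change from line to line. Implied constants may depend on $\Gamma$, $\theta$, $\eps$ and the parameter $\kappa$ of \S\ref{ss:words}. In a probability, a tilde marks an independent copy of a random variable.

\subsection{The approach}
We start, as in \cite{KZ1}, from the identity
\[
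\tr(\gamma A^n)=\tr\gamma+nw\,c(\gamma),
\]
where $c(\gamma)$ is the lower left entry. Over $\mathbb Z$, varying $n$ gives a full residue class. Here it gives only a line in the rank two lattice $\OO$, and we must show that these lines cover almost every admissible point.

We take $\gamma$ to be a random word of norm about $Y=N^{1-\theta}$ with bounded conjugate. By Proposition~\ref{p:growth}, the pair $(\tr\gamma,c(\gamma))$ can be spread over about $Y^{1.89}$ of its $\asymp Y^2$ possible values. The average over $n$ makes up this deficit at most frequencies. At the others we cut the word in two and count collisions of the pieces. The words are modelled on the ensembles of \cite{BK1}, and the use of elementary bilinear estimates in place of spectral theory follows Frolenkov and Kan \cite{FK}. No expansion property of congruence quotients is needed.

\subsection{Notation and terminology}
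We embed $F$ in the ring $\R^2$ by $x\mapsto(x,x')$ and write $\Nm$ for the absolute norm. We use the following standard facts freely.
\begin{itemize}
\item A coset of a nonzero ideal $\mathfrak a$ has $\ll1+v/\Nm\mathfrak a$ points in any rectangle of area $v$ with sides parallel to the axes.
\item The number of divisors of $\mathfrak a$, and the number of square roots of $1$ modulo $\mathfrak a$, are $\ll(\Nm\mathfrak a)^\eps$.
\item A principal ideal has $\ll R^\eps$ generators $x$ with $|x|,|x'|\le R$.
\end{itemize}

The kernel of reduction modulo $q$ on $\Gamma$ is $\Gamma(q)$. Matrices carry the operator norm. With $o=i\in\Hy$ we have $d(o,go)=2\log\|g\|$ and $\|g^{-1}\|=\|g\|$ for $g\in\SL(\R)$. The standard basis of the plane is $e_1,e_2$, and $\angle(u,v)=|\det(u,v)|/(|u||v|)$.

\subsection{Outline}
In \S\ref{s:growth} we prove Proposition~\ref{p:growth}, and in \S\ref{s:words} we build the random words. The Fourier transform of the law of the trace is estimated in \S\ref{s:minor} and \S\ref{s:major}. Theorem~\ref{t:main} is proved in \S\ref{s:proof} and the corollaries in \S\ref{s:examples}. In \S\ref{s:conj} we say what remains open.

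\section{Elements with bounded conjugate}\label{s:growth}

\subsection{A test function on $\Hy\times\Hy$; Proof of Proposition~\ref{p:growth}}
We adapt the classical link between critical exponents and positive superharmonic functions \cite{Su}.

\begin{proof}[Proof of Proposition~\ref{p:growth}]
The hypothesis on $s$ gives $s(1-s)>\lambda/4$. Let $\Gamma$ act on $\Hy\times\Hy$ by $(z,\zeta)\mapsto(\gamma z,\gamma'\zeta)$. The bottom of the spectrum of $\Hy$ is $1/4$. Hence there is a smooth compactly supported point-pair invariant $\chi$ such that $\chi(o,\cdot)$ has $L^2$ norm $1$ and Dirichlet energy $\mathcal E$, with $\lambda\mathcal E<s(1-s)$. Since $f$ is conformal or anticonformal, for each $z$ we have
\[
\int_\Hy\chi(f(z),\zeta)^2\,d\zeta=1,\qquad
\int_\Hy|\nabla_z\,\chi(f(z),\zeta)|^2\,d\zeta=\mathcal E\,\|df(z)\|^2 .
\]
Put $\phi(z,\zeta)=\phi_0(z)\chi(f(z),\zeta)$, where $\phi_0$ is a smooth cutoff on $\Gamma\backslash\Hy$ that passes from $1$ to $0$, with bounded gradient, far out in the cusps. Then $\phi$ is $\Gamma$-invariant and has compact support modulo $\Gamma$. If the cutoff is far enough out, then
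\begin{equation}\label{e:rayleigh}
\int|\nabla_z\phi|^2<s(1-s)\int\phi^2 ,
\end{equation}
the integrals being over $\Gamma\backslash(\Hy\times\Hy)$.

Suppose that the series converges for every compact $\mathcal K$. For $r>0$ define
\[
u(z,\zeta)=\sum_{\gamma\,:\,d(\gamma'o,\zeta)\le r}\cosh^{-2s}\bigl(\tfrac12d(z,\gamma o)\bigr).
\]
This converges locally uniformly, together with its derivatives in $z$, and is $\Gamma$-invariant. On the support of $\phi$, the point $z$ is within a bounded distance of some $\gamma o$. By the Schwarz lemma $f(z)$, and hence $\zeta$, is within a bounded distance of $\gamma'o$. So for large $r$, the function $u$ is bounded below on the support of $\phi$.

The functions $k_s=\cosh^{-2s}(d/2)$ satisfy $-\Delta k_s=s(1-s)k_s+s^2k_{s+1}$. Therefore $-\Delta_zu\ge s(1-s)u$. Integrating by parts in $z$,
\[
0\le\int\Bigl|\nabla_z\phi-\phi\,\frac{\nabla_zu}u\Bigr|^2
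=\int|\nabla_z\phi|^2+\int\phi^2\,\frac{\Delta_zu}u
\le\int|\nabla_z\phi|^2-s(1-s)\int\phi^2 .
\]
This contradicts \eqref{e:rayleigh}.
\end{proof}

From now on $\lambda\le1/5$, and we put
\[
\delta=0.947<\tfrac12\bigl(1+\sqrt{4/5}\,\bigr).
\]

\subsection{Density of the conjugate group}

\begin{Lem}\label{l:dense}
The following hold.
\begin{enumerate}
\item[i.)] The conjugates of the elements of any coset of $\Gamma(q)$ are dense in $\SL(\R)$.
\item[ii.)] There is a hyperbolic $S\in\Gamma$ such that $S'$ is elliptic of infinite order.
\item[iii.)] The closure of $\Gamma$ in $\prod_\fp\SL(\OO_\fp)$ is open.
\end{enumerate}
\end{Lem}

\begin{proof}
By Proposition~\ref{p:growth}, the group $\Gamma'$ is not discrete. It is not virtually solvable, so it is Zariski dense in $\SL$. The Lie algebra of its closure is thus a nonzero ideal, and $\Gamma'$ is dense. As $\SL(\R)$ is connected, i.) follows.

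Elements of finite order in $\SL(F)$ have only finitely many traces, so some $S'$ is elliptic of infinite order. Then $S$ has infinite order, lies in a discrete group, and has trace different from $\pm2$. This gives ii.).

If the pairs $(\gamma,\gamma')$ were not Zariski dense in $\SL\times\SL$, Goursat's lemma would give $|\tr\gamma|=|\tr\gamma'|$ on a subgroup of finite index. This is contrary to ii.). The strong approximation theorem \cite{W} states that a finitely generated subgroup of $\SL(\OO)$ which is Zariski dense in $\SL\times\SL$ has open closure. This gives iii.).
\end{proof}

After squaring $S$ we may assume that it has an eigenvalue $\omega>1$. Let $P=\lim\omega^{-l}S^l$, an idempotent of rank one. For any matrix $M$ we have
\[
PMP=\pi(M)P,\qquad\text{where }\pi(M)=\tr(PM).
\]
The cusp $\infty$ is not a fixed point of $S$. Therefore $Pe_1$, $(1-P)e_1$ and $c(P)$ are all nonzero.

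\begin{Lem}\label{l:steer}
Given a coset of some $\Gamma(q)$, a compact $\mathcal K\subset\SL(\R)$ and $\eta>0$, there are a finite subset $\mathcal F$ of the coset and $c_0>0$ with the following property. For every $b\in\mathcal K$ and all real matrices $M_1,M_2$, some $k\in\mathcal F$ satisfies
\[
\|k'-b\|<\eta,\qquad\|M_1kM_2\|\ge c_0\|M_1\|\|M_2\| .
\]
\end{Lem}

\begin{proof}
Choose finitely many $k_0$ in the coset whose conjugates come within $\eta/2$ of every point of $\mathcal K$. Choose hyperbolic $k_1,k_2\in\Gamma(q)$ with no common fixed point and with $k_1',k_2'$ very close to $1$. Suitable powers of $S$ and of a conjugate $A^lSA^{-l}$ will do. Let $\mathcal F$ consist of all $k_0$, $k_0k_1$ and $k_0k_2$.

For a unit vector $\xi$, the vectors $k_0\xi$, $k_0k_1\xi$, $k_0k_2\xi$ are not all parallel. By compactness, for any unit vector $\xi_1$, one of them has scalar product with $\xi_1$ of modulus at least some $c_0>0$. Take $\xi$ along the major axis of the image of the unit disc under $M_2$, and $\xi_1$ in the direction most expanded by $M_1$.
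\end{proof}

\subsection{Growth at every scale}

\begin{Lem}\label{l:few}
Let $\xi$ be a unit vector and $R,T\ge1$. There are $\ll T^2$ elements $\gamma\in\Gamma$ with $\|\gamma\|\le R$ and $|\gamma\xi|\le T/R$.
\end{Lem}

\begin{proof}
Complete $\xi$ to an oriented orthonormal basis $\xi,\xi^\perp$. For two such elements and any vector $x$,
\[
\gamma_2\gamma_1^{-1}x=\det(x,\gamma_1\xi^\perp)\,\gamma_2\xi+\det(\gamma_1\xi,x)\,\gamma_2\xi^\perp .
\]
Thus $\|\gamma_2\gamma_1^{-1}\|\le2T$. A discrete group has $\ll T^2$ elements of norm at most $2T$.
\end{proof}

\begin{Lem}\label{l:scales}
There is $s>\delta$ such that, for all large $R$, at least $R^{2s}$ elements $\sigma\in\Gamma$ satisfy $\|\sigma\|\le R$ and $\|\sigma'\|\le2$.
\end{Lem}

\begin{proof}
Proposition~\ref{p:growth} gives $s_1>\delta$ and a compact $\mathcal K$ such that, for arbitrarily large $r$, the set
\[
\mathcal S=\{\sigma\in\Gamma:\ r/2<\|\sigma\|\le r,\ \sigma'\in\mathcal K\}
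\]
has at least $r^{2s_1}$ elements. The constants below do not depend on $r$.

Suppose that $\|g'\|\le2$ and $\sigma\in\mathcal S$. Lemma~\ref{l:steer} provides $k$, from a fixed finite set, such that $h=gk\sigma$ has $\|h'\|\le2$ and $\|h\|\asymp r\|g\|$. If $\xi$ is the unit vector most contracted by $h$, then $|\sigma\xi|\le\|gk\|/\|h\|\ll1/r$. By Lemma~\ref{l:few}, each $h$ comes from $O(1)$ pairs $(g,\sigma)$.

Iterating $l$ times gives, for some constant $C$, at least $(r^{2s_1}/C)^l$ elements of norm at most $(Cr)^l$. Take $\delta<s<s_1$ and $r$ large.
\end{proof}

\section{Blocks and random words}\label{s:words}

\subsection{The blocks}

\begin{Lem}\label{l:blocks}
Let $\eta>0$. For every sufficiently large integer $j$ and every $b\in\SL(\R)$ with $\|b\|\le2$, there are a finite nonempty set $\mathcal G\subset\Gamma$, a real number $\mu$ with $e^{j/2}\le|\mu|\le e^{2j}$, and $b_1\in\SL(\R)$ with $\|b_1-b\|\le\eta$, such that:
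\begin{enumerate}
\item[i.)] every $\gamma\in\mathcal G$ has $\|\gamma/\mu-P\|\le j^{-2}$ and $\|\gamma'-b_1\|\le j^{-2}$;
\item[ii.)] for every unit vector $\xi$, the proportion of $\gamma\in\mathcal G$ with $|\gamma^{-1}\xi|\le j/|\mu|$ is at most $|\mu|^{-2\delta}$.
\end{enumerate}
\end{Lem}

\begin{proof}
Apply Lemma~\ref{l:scales} with $R=e^j$, and discard the $O(R^{4/3})$ elements of norm less than $R^{2/3}$. For each remaining $\sigma$, two applications of Lemma~\ref{l:steer} give $k_1,k_2$ from a fixed finite set such that $g=k_1\sigma k_2$ has $\|g'-b\|\le\eta/2$ and $|\pi(g)|\asymp\|g\|\asymp\|\sigma\|$.

The powers of $S'$ return to any neighborhood of $1$ with bounded gaps. So we can choose $l\asymp\log j$ such that all the elements $\gamma=S^lgS^l$ satisfy
\[
\|\gamma'-b\|\le\eta,\qquad\gamma=\omega^{2l}\pi(g)\bigl(P+O(j^{-3})\bigr).
\]
Each $\gamma$ comes from $O(1)$ elements $\sigma$. Sort the $\gamma$ by the sign of $\pi(g)$, and by the values of $\log|\pi(g)|$ and of $\gamma'$ to within $j^{-3}$. There are $j^{O(1)}$ classes. Let $\mathcal G$ be the largest, and read off $\mu=\omega^{2l}\pi(g)$ and $b_1=\gamma'$ from one of its elements.

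Then i.) holds, $R^{1/2}\le|\mu|\le j^{O(1)}R$, and $|\mathcal G|\ge j^{-O(1)}R^{2s}$. By Lemma~\ref{l:few}, only $O(j^2)$ elements are counted in ii.). Since $s>\delta$, this proves ii.).
\end{proof}

We call $\mathcal G$ a \emph{block of index $j$}, and $\mu$ its \emph{multiplier}.

\subsection{The middle letter}
One letter of our words will be used to prescribe their size, their conjugate and their congruence class independently.

\begin{Lem}\label{l:middle}
Fix a coset of $\Gamma(q)$, a matrix $b\in\SL(\R)$ and $\eta>0$. For every real $\mu$ of sufficiently large modulus, the coset contains an element $z$ with $\|z/\mu-P\|<\eta$ and $\|z'-b\|<\eta$.
\end{Lem}

\begin{proof}
We write $\approx$ for equality up to a relative error that is sufficiently small in terms of the data already chosen. By Lemma~\ref{l:steer}, the coset contains $g$ with $g'\approx b$ and $\pi(g)\ne0$. Put
\[
p_k=\pi(A^k)\pi(A^{-k})=1-k^2w^2c(P)^2 .
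\]
Fix $k$ so large that $p_k<-1$ and $p_{k+1}/p_k\approx1$. For a fixed value of $i+j$, the products $p_k^ip_{k+1}^j$ with $i,j\ge0$ have sign $(-1)^{i+j}$ and form a geometric progression of ratio $p_{k+1}/p_k>1$. The ranges of the progressions for $i+j$ and $i+j+2$ overlap once $i+j$ is large. So there is $x_0$ such that every real $x$ with $|x|\ge x_0$ satisfies $x\approx p_k^ip_{k+1}^j$ for some $i,j$.

Let $\mathcal L$ be the set of $l>0$ with $S^l\in\Gamma(q)$ and $(S')^l\approx1$. Its gaps are bounded, say by $l_1$. Finitely many pairs $(i,j)$, all with $i+j<n_0$ say, suffice for the range $x_0\le|x|\le x_0\omega^{l_1}$. Now take $U=S^{l_0}\in\Gamma(q)$, and for these pairs put
\[
y_{ij}=(UA^kUA^{-k})^i\,(UA^{k+1}UA^{-k-1})^j\,U^{2(n_0-i-j)}\in\Gamma(q).
\]
If $l_0$ is large enough and $U'$ is close enough to $1$, then $y_{ij}'\approx1$ and $y_{ij}\approx\omega^{2l_0n_0}p_k^ip_{k+1}^jP$. For large $l\in\mathcal L$, the element $z=y_{ij}\,g\,S^l$ lies in the given coset and satisfies
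\[
z'\approx b,\qquad z\approx\omega^{2l_0n_0+l}\,\pi(g)\,p_k^ip_{k+1}^j\,P .
\]
Choose first $l$ and then $(i,j)$ so that the scalar on the right is $\approx\mu$.
\end{proof}

\subsection{The words}\label{ss:words}
Let $N$ be large, and put
\[
X=N^\theta,\qquad Y=N^{1-\theta},\qquad N_1=XY,\qquad N_2=X,\qquad X_0=Y^{1/9}.
\]
The hypothesis on $\theta$ says that
\begin{equation}\label{e:range}
X_0\le X\le Y^{1/4}.
\end{equation}
Fix $\kappa\in(0,1)$. We aim at the integers of the \emph{target region}
\[
\kappa N_1\le|t|\le N_1,\qquad\kappa N_2\le|t'|\le N_2 .
\]
Take $C_0$ large in terms of $\kappa$, then $\eta_0$ small in terms of $C_0$, and then $j_0$ large in terms of $\eta_0$.

Use Lemma~\ref{l:blocks}, with $\eta=\eta_0$, to choose \emph{left} blocks of indices $j_0,j_0+1,\dots$ in turn. At each step let $b$ be the inverse of the product, from left to right, of the matrices $b_1$ already obtained. All of these products then stay within $O(\eta_0)$ of $1$. Choose \emph{right} blocks in the same way, multiplying from right to left.

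Let $J$ be maximal such that the product of the multipliers of all blocks of index at most $J$ has modulus at most $Y/\log Y$. Define $\mu_*$ so that this product is $Y/\mu_*$. Then $J\asymp\sqrt{\log Y}$ and $\log Y\le|\mu_*|\le e^{O(J)}$.

\begin{Def}\label{d:word}
Write $b_x=\left(\begin{smallmatrix}1&0\\x&1\end{smallmatrix}\right)$. An element $z\in\Gamma$ is an \emph{allowed middle letter} if $\|z/\mu_*-P\|\le\eta_0$ and $\|z'-b_x\|\le\eta_0$ for some $x$ with $C_0^{-1}\le|x|\le C_0$.

Given such a $z$, the \emph{random word} $\gamma=\gamma_1\gamma_2\cdots$ is a product of independent letters. In order, these are uniform elements of the left blocks of indices $j_0,\dots,J$, then $z$, then uniform elements of the right blocks of indices $J,\dots,j_0$. Let $n$ be an independent uniform integer with $X/C_0\le|n|\le C_0X$. We denote by $\rho_z$ the law on $\OO$ of
\[
t=\tr(\gamma A^n)=\tr\gamma+nw\,c(\gamma).
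\]
\end{Def}

Until \S\ref{s:proof} the letter $z$ is fixed, and all estimates are uniform in $z$.

Let $\mu_i$ be the multiplier in position $i$, with $\mu_*$ in the middle. For an interval $I$ of positions, let $\gamma_I$ and $\mu_I$ be the products of the $\gamma_i$ and of the $\mu_i$ over $I$. We call $M_I=|\mu_I|$ the \emph{size} of $I$. Since $P$ is idempotent and $\sum j^{-2}$ converges, expanding the product gives $\gamma_I/\mu_I=P+O(\eta_0)$. Taking adjugates gives $\gamma_I^{-1}/\mu_I=1-P+O(\eta_0)$. Likewise $\gamma_I'=1+O(\eta_0)$ if $I$ avoids the middle. The constants in these three statements depend only on $P$. Consequently
\begin{equation}\label{e:sizes}
\|\gamma_I\|\asymp|\gamma_I^{\pm1}e_1|\asymp M_I,\qquad\|\gamma_I'\|\ll1,\qquad|c(\gamma)|\asymp Y,\qquad|c(\gamma)'|\asymp1 .
\end{equation}

An \emph{end segment} is an initial or final interval of positions, possibly empty. The $i$th letter from the nearer end has size $e^{O(i)}$, while the first $i$ letters together have size at least $e^{i^2/4}$. Therefore, for $1\le D\le Y$,
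\begin{equation}\label{e:cut}
\text{the longest segment of size at most $D$ at either end has size $\gg D^{1-\eps}$.}
\end{equation}

\begin{Lem}\label{l:spread}
Let $I$ be an interval contained in an end segment of size $D$, let $\xi$ be a unit vector, and let $C\ge1$. The probability that some $v\ne0$ satisfies
\[
|\gamma_Iv|\ge M_I|v|/C\quad\text{and}\quad\angle(\gamma_Iv,\xi)\le CM_I^{-2}
\]
is $\ll_CM_I^{-2\delta}D^\eps$. In particular, this bounds the probability that $\gamma_Ie_1$ has a given direction.
\end{Lem}

\begin{proof}
Decomposing $\xi$ along $\gamma_Iv$ and its orthogonal gives $|\gamma_I^{-1}\xi|\ll1/M_I$. Write $I=[k,l]$ and $\xi_i=\gamma_{[k,i]}^{-1}\xi$. Since $\xi_i=\gamma_{[i+1,l]}\gamma_I^{-1}\xi$, we get $|\xi_i|\asymp1/M_{[k,i]}$ from \eqref{e:sizes}. Hence, with one constant $C_1$,
\[
|\gamma_i^{-1}\xi_{i-1}|\le C_1|\xi_{i-1}|/|\mu_i|\qquad\text{for all }i\in I .
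\]
The vector $\xi_{i-1}$ depends only on the earlier letters. By Lemma~\ref{l:blocks}, the inequality has conditional probability at most $|\mu_i|^{-2\delta}$ at each block of index at least $C_1$. Omitting the other blocks costs a constant. Omitting the middle letter, if it is in $I$, costs $|\mu_*|^{2\delta}\ll D^\eps$.
\end{proof}

\subsection{Frequencies}
Let $d_F$ be the discriminant of $F$, and put $\psi(x_1,x_2)=\exp(2\pi i(x_1-x_2)/\sqrt{d_F})$. The pairing $\psi(\alpha t)$ identifies the dual group of $\OO$ with $\mathbb T=\R^2/\OO$. We write $\hat\rho_z(\alpha)=\EE\,\psi(\alpha t)$.

Suppose that $\alpha=r+\beta$, with $r\in F/\OO$ and $\beta=(\beta_1,\beta_2)\in\R^2$. Let $\fq$ be the annihilator of $r$, let $Q=\Nm\fq$, and let $m$ be the least positive integer in $\fq$. Thus $m$ is the additive order of $r$, and $m\le Q\le m^2$. Put
\begin{equation}\label{e:KL}
K_i=\max(1,N_i|\beta_i|),\qquad L_i=\max(1,K_i/X),\qquad L=\max(L_1,L_2).
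\end{equation}
We call $\alpha$ \emph{major} if it has a representation with $mL\le X_0$, and \emph{minor} otherwise. For $T\ge1$, let $\mathfrak M_T$ be the set of $\alpha$ that have a representation with $QK_1K_2\le T$. The next two sections prove the following.

\begin{Prop}\label{p:flat}
Uniformly in $T$ and in the allowed middle letter $z$,
\[
\int_{\mathbb T\setminus\mathfrak M_T}|\hat\rho_z|^2\ll\frac{T^{-1/1500}+Y^{-1/200}}{N_1N_2}.
\]
\end{Prop}

Both sections use duality. The norm of $\hat\rho_z$ in $L^2(\mathcal R)$ is the supremum of $|\int_{\mathcal R}\Theta\hat\rho_z|$ over all $\Theta$ of norm $1$. For such $\Theta$ and a symmetric kernel $k\ge0$, Schur's test gives
\begin{equation}\label{e:schur}
\iint|\Theta(\alpha)\Theta(\tilde\alpha)|\,k(\alpha,\tilde\alpha)\,d\alpha\,d\tilde\alpha\le\sup_{\alpha\in\mathcal R}\int_{\mathcal R}k(\alpha,\tilde\alpha)\,d\tilde\alpha .
\end{equation}

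\section{Minor frequencies, by way of the parabolic element}\label{s:minor}

\subsection{Trace and lower left entry almost determine the word}

\begin{Lem}\label{l:pair}
We have $\PP\bigl(\tr\gamma=\tr\tilde\gamma,\ c(\gamma)=c(\tilde\gamma)\bigr)\ll Y^{-2\delta+\eps}$.
\end{Lem}

\begin{proof}
Fix $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$. A word with the same trace and the same $c$ is determined by its upper left entry $a+x$, and
\[
x(x+a-d)\equiv0\pmod c .
\]
Let $\fe$ be the ideal of largest norm with $c\in\fe^2$ and $a-d\in\fe$. Suppose that $\fp^l$ and $\fp^e$ exactly divide $c$ and $\fe$. Then one of $x$ and $x+a-d$ lies in $\fp^{l-e}$, so there are at most $2\Nm\fp^e$ solutions modulo $\fp^l$. By \eqref{e:sizes} we have $|x|\ll Y$, $|x'|\ll1$ and $\Nm c\asymp Y$, so each class modulo $c$ contains $O(1)$ possible $x$. By Lemma~\ref{l:spread}, each value of $\tilde\gamma$ has probability $\ll Y^{-2\delta+\eps}$. It thus suffices to show that $\EE\,\Nm\fe\ll1$.

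Now fix an ideal $\fe$, of norm $E$ with $E^2\ll Y$. If $c\in\fe^2$ and $a-d\in\fe$, then $a^2\equiv1\pmod\fe$. Fix one of the $O(E^\eps)$ possible classes of $a$. Let $I$ be the longest final segment of size at most $E^2$, and condition on the letters outside $I$. Let $v$ and $v+x$ be two values of $\gamma_Ie_1$ compatible with these conditions. Then
\[
x_1,x_2\in\fe,\qquad v_1x_2\equiv v_2x_1\pmod{\fe^2},\qquad|x_i|\ll E^2,\qquad|x_i'|\ll1 .
\]
Put $\mathfrak g=v_1\OO+\fe$. As $v_1$ and $v_2$ are coprime, $x_1\in\fe\mathfrak g$, which leaves $\ll E/\Nm\mathfrak g$ values. Given $x_1$, the class of $x_2$ modulo $\fe^2\mathfrak g^{-1}$ is determined, which leaves $\ll\Nm\mathfrak g$ values.

So there are $\ll E$ compatible values of $\gamma_Ie_1$. Each has probability $\ll E^{-4\delta+\eps}$, by \eqref{e:cut} and Lemma~\ref{l:spread}. The expectation is therefore $\ll\sum_\fe(\Nm\fe)^{2-4\delta+\eps}$, which converges because $4\delta>3$.
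\end{proof}

\subsection{Averaging over the parabolic exponent}
Let $\mathcal B=[-1/Y,1/Y]\times[-1,1]$.

\begin{Lem}\label{l:multiples}
Let $\alpha$ be minor and $C\ge1$. The number of integers $k$ with $|k|\le CX$ and $kw\alpha\in\OO+CX\mathcal B$ is $\ll_CX/X_0$.
\end{Lem}

\begin{proof}
This is clear if these integers are more than $X_0$ apart. Otherwise there is $k_0$ with $1\le k_0\le X_0$ and $k_0w\alpha\in\OO+2CX\mathcal B$. We can then write $\alpha=r+\beta$ with $k_0wr\in\OO$ and $k_0w\beta\in2CX\mathcal B$. Since $\alpha$ is minor, this representation has $mL>X_0$.

For each $k$ that is counted, there is $p\in k_0^{-1}\OO$ with
\[
p\equiv-kwr\pmod\OO,\qquad kw\beta-p\in CX\mathcal B .
\]
The integer $k_0p$ lies in $O(X^2)\mathcal B$. By \eqref{e:range} this rectangle has bounded area, so there are $O(1)$ values of $p$. Fix one. The first condition determines $k$ modulo the order of $wr$, which is $\gg m$. The second, together with $|k|\le CX$, confines $k$ to an interval of length $\ll X/L$. The count is thus $\ll1+X/(mL)\ll X/X_0$.
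\end{proof}

\begin{Prop}\label{p:minor}
The integral of $|\hat\rho_z|^2$ over the minor frequencies is $\ll Y^{-1/200}/(N_1N_2)$.
\end{Prop}

\begin{proof}
Let $\Theta$ be supported on the minor frequencies and have norm $1$. For $x,y\in\OO$ put
\[
\Psi(x,y)=\EE_n\int\Theta(\alpha)\,\psi(\alpha x+nw\alpha y)\,d\alpha ,
\]
so that $\int\Theta\hat\rho_z=\EE\,\Psi(\tr\gamma,c(\gamma))$. By rescaling a fixed function, choose a Schwartz function $\Phi\ge0$ on $\R^2$ that is at least $1$ at all possible values of $\tr\gamma$ and $c(\gamma)$, and whose Fourier transform is $O(Y)$ and supported in $\mathcal B$. By Cauchy--Schwarz and Lemma~\ref{l:pair},
\[
\Bigl|\int\Theta\hat\rho_z\Bigr|^2\ll Y^{-2\delta+\eps}\sum_{x,y\in\OO}\Phi(x)\Phi(y)|\Psi(x,y)|^2 .
\]
Expand the square and apply Poisson summation and \eqref{e:schur}. The right side is
\[
\ll Y^{2-2\delta+\eps}\sup_{\alpha\ \mathrm{minor}}\int_{\mathbb T}\PP\bigl(\alpha-\tilde\alpha\in\OO+\mathcal B,\ \ nw\alpha-\tilde nw\tilde\alpha\in\OO+\mathcal B\bigr)\,d\tilde\alpha .
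\]
Write $\tilde\alpha=\alpha+\beta$ with $\beta\in\mathcal B$. The second condition becomes
\[
(n-\tilde n)w\alpha-\tilde nw\beta\in\OO+\mathcal B .
\]
It forces $(n-\tilde n)w\alpha\in\OO+O(X)\mathcal B$, which has probability $\ll1/X_0$ by Lemma~\ref{l:multiples}. Given $n$ and $\tilde n$, only $O(1)$ points of $\OO$ can occur, since $X\mathcal B$ has bounded area. Each confines $\beta$ to a set of area $\ll1/(X^2Y)=1/(N_1N_2)$. Finally, $2-2\delta-1/9<-1/200$.
\end{proof}

\section{Major frequencies, by way of collisions}\label{s:major}

Fix an ideal $\fq$, with $Q$ and $m$ as before. In this section $K_1,K_2\ge1$ are fixed powers of $2$, and $L_1,L_2,L$ are formed from them as in \eqref{e:KL}. We assume that $mL\le X_0$. Let $\mathcal R$ be the set of pairs $\alpha=(r,\beta)$ such that $r$ has annihilator $\fq$ and
\[
K_i\le\max(1,N_i|\beta_i|)<2K_i\qquad(i=1,2).
\]
It carries the product of counting measure and Lebesgue measure. Put
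\[
Z_1=QL_1L_2,\qquad Z_2=QK_1K_2,\qquad K_*=\min(K_2,X),\qquad W=K_1Q\max(Q,K_*).
\]
Then $K_2=L_2K_*$. From $Q\le m^2$ and $mL\le X_0\le X$ we obtain
\begin{equation}\label{e:relations}
Z_1\le X_0^2,\qquad Z_2\le Z_1X^2,\qquad L_1^2\le K_1,\qquad L_2\le K_* .
\end{equation}

We cut the word as $\gamma=gh$, where $g$ is the product over an initial segment of size $R$, and we put $H=hA^n$. Then $t=\tr(gH)$, with $g$ and $H$ independent. By \eqref{e:sizes},
\begin{equation}\label{e:columns}
|He_1|\asymp Y/R,\qquad|He_2|\asymp XY/R,\qquad|H'e_1|\asymp1,\qquad|H'e_2|\asymp X .
\end{equation}

\subsection{The double large sieve}
The following is a form of the inequality of Bombieri and Iwaniec \cite{BI}.

\begin{Lem}\label{l:sieve}
Let $\mathcal A$ be a finite abelian group, let $x$ be a random point of $\mathcal A\times[-C,C]^d$, and let $\Lambda_1,\dots,\Lambda_d\ge1$. Let $\nu$ be a finite complex measure on the characters of $\mathcal A\times\R^d$ whose $i$th real frequency has modulus at most $C\Lambda_i$ for each $i$. Put $\Psi=\int\chi\,d\nu(\chi)$. Then
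\[
|\EE\,\Psi(x)|^2\ll_{C,d}|\mathcal A|\,\Lambda_1\cdots\Lambda_d\cdot\PP(x\sim\tilde x)\cdot(|\nu|\otimes|\nu|)\{\chi\sim\tilde\chi\}.
\]
Here $x\sim\tilde x$ means that the components in $\mathcal A$ agree and $|x_i-\tilde x_i|\le1/\Lambda_i$ for all $i$. Also $\chi\sim\tilde\chi$ means that the characters agree on $\mathcal A$ and their real frequencies differ by at most $1$.
\end{Lem}

\begin{proof}
Take a real Schwartz function $\varphi$ that is at least $1$ on the cube and has spectrum in $[-1/2,1/2]^d$. Then $\varphi\Psi=(\varphi\Psi)*k$ in the real variables, where $k(y)=\prod\Lambda_ik_0(\Lambda_iy_i)$ for a fixed Schwartz function $k_0$. If $\mathcal P$ is the law of $x$, it follows that
\[
\EE|\Psi(x)|\le\bigl\|\mathcal P*|k|\bigr\|_2\,\|\varphi\Psi\|_2 ,
\]
with probability Haar measure on $\mathcal A$. Divide $\R^d$ into cells of sides $1/\Lambda_i$. By Young's inequality, the square of the first factor is $\ll|\mathcal A|\prod\Lambda_i$ times the sum of the squared masses of the cells. This sum is at most $\PP(x\sim\tilde x)$. Expanding the square of the second factor gives the remaining term.
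\end{proof}

We apply this to the point $(g\bmod\fq,\ g/R,\ g')$ of $\mathrm M_2(\OO/\fq)\times\R^8$. For each $\alpha\in\mathcal R$ and each $H$, the quantity $\psi(\alpha\tr gH)$ is the value of a character at this point. The first row of $g$ is paired with $He_1$, and the second with $He_2$. By \eqref{e:columns} we may take $\Lambda=L_1$ and $\Lambda=K_1$ on the two rows of $g/R$, and $\Lambda=L_2$ and $\Lambda=K_2$ on the two rows of $g'$. Thus $|\mathcal A|\prod\Lambda_i=Z_1^2Z_2^2$. Duality and \eqref{e:schur} give
\begin{equation}\label{e:bilinear}
\int_{\mathcal R}|\hat\rho_z|^2\ll Z_1^2Z_2^2\cdot\PP(g\sim\tilde g)\cdot\sup_{\alpha,H}\int_{\mathcal R}\PP_{\tilde H}\bigl((\alpha,H)\sim(\tilde\alpha,\tilde H)\bigr)\,d\tilde\alpha .
\end{equation}

\subsection{Collisions of the first factor}
The count below is in the style of Sarnak and Xue \cite{SX}.

\begin{Lem}\label{l:first}
We have
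\[
\PP(g\sim\tilde g)\ll R^\eps\Bigl(R^{-2\delta}+\frac{R^{2-4\delta}}{Z_2}+\frac{R^{4-4\delta}}{Z_1Z_2^2}\Bigr).
\]
\end{Lem}

\begin{proof}
Suppose that $g\sim\tilde g$, and put $k=\tilde gg^{-1}=(k_{ij})$. Given $g$ and $k$, the probability that $\tilde g=kg$ is $\ll R^{-2\delta+\eps}$ by Lemma~\ref{l:spread}.

If $k_{21}=0$, then $k$ fixes the cusp $\infty$, so $\pm k$ is a translation. The second row of $g$ has length $|g^{-1}e_1|\asymp R$, and $\|kg\|\ll R$. Hence the translation is bounded, and there are $O(1)$ such $k$. They give the first term.

Now let $k_{21}\ne0$. The matrix $k-1=(\tilde g-g)g^{-1}$ has entries in $\fq$. Its second row $y$ satisfies
\[
|yg|\ll R/K_1,\qquad|y'|\ll1/K_2 .
\]
Restrict to a dyadic range $|y|\asymp B$. Necessarily $QK_2\ll B\ll R^2/K_1$. Each entry of $y$ has $\ll B/(QK_2)$ possible values. Next, $2-\tr k=\det(\tilde g-g)$ lies in $\fq^2$. It is $\ll R^2/(L_1K_1)$, and its conjugate is $\ll1/(L_2K_2)$. So $\tr k$ has $\ll1+R^2/(Z_1Z_2)$ possible values.

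The values of $k_{22}$ and $\tr k$ determine $k_{12}k_{21}=k_{11}k_{22}-1$. If this is nonzero, they determine $k$ up to $O(R^\eps)$ choices. If it is zero, then $k_{12}=0$, and $k$ is determined by $k_{21}$ and the unit $k_{22}$. In all, the number of $k$ in the dyadic range is
\[
\ll R^\eps\,\frac B{QK_2}\Bigl(1+\frac{R^2}{Z_1Z_2}\Bigr).
\]

For a given $k$, the bound on $yg$ shows that $ge_1$ makes an angle $\ll1/(K_1B)$ with the kernel of $y$. Apply Lemma~\ref{l:spread} to the longest initial segment of $g$ of size at most $(K_1B)^{1/2}$. It shows that this has probability $\ll(K_1B)^{-\delta}R^\eps$. Finally,
\[
\frac B{QK_2}(K_1B)^{-\delta}=\frac{(K_1B)^{1-\delta}}{Z_2}\ll\frac{R^{2-2\delta}}{Z_2}.
\]
Summing over the dyadic ranges gives the other two terms.
\end{proof}

\subsection{Collisions of the second factor}

\begin{Lem}\label{l:second}
Suppose that $R\le Z_2^3$ and $R^2W\le Y^2$. Then the supremum in \eqref{e:bilinear} is
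\[
\ll\frac{Z_2^\eps}{W^\delta\,mL\,N_1N_2}.
\]
\end{Lem}

\begin{proof}
Fix $\alpha$ and $H$. The relation $(\alpha,H)\sim(\tilde\alpha,\tilde H)$ implies
\begin{equation}\label{e:collide}
rH\equiv\tilde r\tilde H\ (\mathrm{mod}\ \OO),\qquad\|\beta_1H-\tilde\beta_1\tilde H\|\ll1/R,\qquad\|\beta_2H'-\tilde\beta_2\tilde H'\|\ll1 .
\end{equation}
By \eqref{e:columns}, for each $\tilde H$ this confines $\tilde\beta$ to a set of area $\ll1/(N_1N_2)$. Write $\tilde r=ur$, with $u$ a unit modulo $\fq$. Then $H\equiv u\tilde H\pmod\fq$, and determinants give $u^2\equiv1$. Fix one of the $O(Q^\eps)$ values of $u$. It remains to show that \eqref{e:collide} is solvable in $\tilde\beta$ with probability $\ll W^{-\delta}Z_2^\eps/(mL)$. Recall that $\tilde H=\tilde hA^{\tilde n}$, so that
\begin{equation}\label{e:shear}
\tilde He_1=\tilde he_1,\qquad\tilde He_2=\tilde nw\,\tilde he_1+\tilde he_2 .
\end{equation}

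\smallskip\noindent
{\bf Step 1: The exponent $\tilde n$.} Given $\tilde h$, the congruence determines $\tilde nw$ modulo $\fq$. It thus determines $\tilde n$ modulo an integer that is $\gg m$.

We claim that $\tilde n$ also lies in a fixed interval of length $\ll X/L$. This is trivial if $L=1$. Suppose that $L=L_1>1$, and put $\xi_j=R\beta_1He_j$. Then $|\xi_1|\asymp L$. By \eqref{e:collide} and \eqref{e:shear}, and since $L\le X$, we have $\xi_2=\tilde nw\,\xi_1+O(X)$. This proves the claim. If $L=L_2>1$, use $\xi_j=\beta_2H'e_j$ instead.

Since $mL\le X$, the conditions on $\tilde n$ have probability $\ll1/(mL)$, for every $\tilde h$.

\smallskip\noindent
{\bf Step 2: The beginning of $\tilde h$.} Comparing second columns in \eqref{e:collide} gives $\angle(\tilde He_2,He_2)\ll1/K_1$. Let $I_1$ be the longest initial segment of $\tilde h$ of size at most $K_1^{1/2}$. Its size is $\gg K_1^{1/2}Z_2^{-\eps}$, by \eqref{e:cut}. Whatever $\tilde n$ and the later letters may be, the event of Lemma~\ref{l:spread} must occur for $I_1$ and the direction of $He_2$. It has probability $\ll K_1^{-\delta}Z_2^\eps$.

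\smallskip\noindent
{\bf Step 3: The end of $\tilde h$.} The vector $\tilde he_1$ is determined modulo $\fq$. Moreover $\angle(\tilde H'e_2,H'e_2)\ll1/K_2$, and so \eqref{e:shear} gives $\angle(\tilde h'e_1,H'e_2)\ll1/K_*$.

Let $I_2$ be the longest final segment of size at most $c_1(W/K_1)^{1/2}$, where $c_1$ is a small constant. If that number is less than $1$, this step can be omitted. Since $R^2W\le Y^2$, the segment $I_2$ lies in $\tilde h$ and is disjoint from $I_1$. Condition on the letters outside $I_2$. Two compatible values $v_1,v_2$ of $\tilde\gamma_{I_2}e_1$ satisfy
\[
v_1\equiv v_2\pmod\fq,\qquad\angle(v_1',v_2')\ll1/K_* .
\]
If $Q\ge K_*$, the coordinates of $v_1-v_2$ lie in $\fq$ and have norm $\ll c_1Q$, so they vanish. If $Q<K_*$, then $\det(v_1,v_2)$ lies in $\fq$ and has norm $\ll c_1^2Q$, so it vanishes. In both cases the direction of $\tilde\gamma_{I_2}e_1$ is determined. By Lemma~\ref{l:spread} the conditional probability is $\ll(W/K_1)^{-\delta}Z_2^\eps$.

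\smallskip
The product of the three bounds is as required.
\end{proof}

\subsection{Choosing the cut; Proof of Proposition~\ref{p:flat}}

\begin{Prop}\label{p:major}
We have
\[
\int_{\mathcal R}|\hat\rho_z|^2\ll\frac{Z_2^{-1/500+\eps}}{m\,N_1N_2}.
\]
\end{Prop}

\begin{proof}
Put
\[
V=\frac{Z_1^2Z_2^2}{W^\delta L},\qquad D^{2\delta}=VZ_2^{1/500}.
\]
Then $1\le V\le Z_2^4$, so $1\le D\le Z_2^3$. By \eqref{e:relations} and \eqref{e:range} we have $Z_2\le Y$ and
\begin{equation}\label{e:length}
(D^2W)^\delta\le Z_1^2Z_2^{2+1/500}\le X_0^8X^4\,Y^{1/500}\le Y^{17/9+1/500}\le Y^{2\delta}.
\end{equation}
Cut the word after the longest initial segment of size at most $D$. Then $D^{1-\eps}\ll R\le D$, and Lemma~\ref{l:second} applies. By \eqref{e:bilinear} it suffices to prove that $V\,\PP(g\sim\tilde g)\ll Z_2^{-1/500+\eps}$.

The first term of Lemma~\ref{l:first} contributes exactly this. The second term is no larger than the first, since $R^{2-2\delta}\le Z_2$. For the third, put $\eta=2(1-\delta)/\delta<0.112$, so that $(1+\eta)\delta=2-\delta=1.053$. Its contribution is at most $Z_2^{\eta/500+\eps}$ times
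\[
\frac{V^{1+\eta}}{Z_1Z_2^2}=\frac{Z_1^{1+2\eta}Z_2^{2\eta}}{W^{2-\delta}L^{1+\eta}}.
\]
Use $W\ge K_1Q^{7/5}K_*^{3/5}$, $L\ge L_2$ and $K_2=L_2K_*$. The last quantity is at most
\begin{align*}
&Q^{1+4\eta-\frac75(2-\delta)}\cdot L_1^{1+2\eta}K_1^{2\eta-(2-\delta)}\cdot L_2^{3\eta}K_*^{2\eta-\frac35(2-\delta)}\\
&\qquad\le Q^{-0.026}\cdot L_1^{1.224}K_1^{-0.829}\cdot L_2^{0.336}K_*^{-0.407}.
\end{align*}
By \eqref{e:relations} this is at most $Q^{-0.026}K_1^{-0.217}K_2^{-0.035}\le Z_2^{-1/40}$, which is more than enough.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:flat}]
The minor frequencies are covered by Proposition~\ref{p:minor}. A major frequency outside $\mathfrak M_T$ comes from one of the sets $\mathcal R$ with $Z_2>T/4$. An ideal $\fq$ with a given $m$ divides $m$, so there are $O(m^\eps)$ of them, and $Q\ge m$. By Proposition~\ref{p:major} these sets contribute
\[
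\ll\frac{T^{-1/1500}}{N_1N_2}\sum_{m}\sum_{K_1,K_2}m^{-1+\eps}(mK_1K_2)^{-1/1000}.
\]
The sum converges, as $K_1$ and $K_2$ run over powers of $2$.
\end{proof}

\section{Local densities; Proof of Theorem~\ref{t:main}}\label{s:proof}

\subsection{The singular series}
For $x\in\OO$, let $\mathfrak S_q(x)$ be $q^2$ times the proportion of elements of $\Gamma/\Gamma(q)$ whose trace is congruent to $x$ modulo $q$.

\begin{Lem}\label{l:local}
There is $q_1$ such that the admissible integers form a nonempty union of classes modulo $q_1$. Uniformly over the multiples $q$ of $q_1$,
\[
q^{-2}\sum_{x\bmod q,\ x\ \mathrm{admissible}}\mathfrak S_q(x)^{-1}\ll1 .
\]
\end{Lem}

\begin{proof}
By Lemma~\ref{l:dense}, for some even $q_0$ the closure of $\Gamma$ is $\Gamma_0\times\prod_{\fp\nmid q_0}\SL(\OO_\fp)$, with $\Gamma_0$ open in $\prod_{\fp\mid q_0}\SL(\OO_\fp)$. The function $\mathfrak S_q$ factors accordingly.

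The trace is a submersion at every non-scalar matrix. Each $x\in\tr\Gamma_0$ is the trace of an element of $\Gamma_0$ with no scalar component, because a scalar component can be multiplied by a unipotent matrix close to $1$. So, near $x$, the law of the trace on $\Gamma_0$ dominates a positive multiple of Haar measure. By compactness, $\tr\Gamma_0$ is a union of classes modulo some $q_1$, which we take to be a multiple of $q_0$. For $q_1\mid q$, the corresponding factor of $\mathfrak S_q$ is bounded below on these classes.

Let $\fp\nmid q_0$ have norm $p$, and let $1+\chi_\fp(x)$ be the number of distinct roots of $u^2-xu+1$ modulo $\fp$. There are $p(p^2-1)/(p-\chi_\fp(x))$ non-scalar elements of trace $x$ in $\SL(\OO/\fp)$. By Hensel's lemma, if $\fp\mid q$, the factor of $\mathfrak S_q(x)$ at $\fp$ is at least $(1-\chi_\fp(x)/p)^{-1}$.

Thus $x$ is admissible exactly when $x\in\tr\Gamma_0$, and then
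\[
\mathfrak S_q(x)^{-1}\ll\prod_{\fp\mid q,\ \fp\nmid q_0}\Bigl(1-\frac{\chi_\fp(x)}{\Nm\fp}\Bigr).
\]
Since $\sum_{x\bmod\fp}\chi_\fp(x)=-1$, the mean of this product over $x$ is $\prod(1+\Nm\fp^{-2})\ll1$.
\end{proof}

\subsection{Completing the proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Let $\mathcal X$ be the set of admissible integers in the target region that are not traces. Fix a large integer $T$ and put $q=q_1T!$. Let $\tau>0$ be small in terms of $T$, and put
\[
\mathcal D=\{y\in q\OO:\ |y|\le\tau N_1,\ |y'|\le\tau N_2\}.
\]
For large $N$ we have $|\mathcal D|\asymp\tau^2N_1N_2/q^2$. Implied constants below are independent of $T$ and $\tau$ unless indicated.

\smallskip\noindent
{\bf Step 1: A random middle letter.} Let $\eta>0$ be small in terms of $\tau$. Choose $x$ uniformly among the multiples of $\eta$ with $C_0^{-1}\le|x|\le C_0$. Independently, choose a uniform coset of $\Gamma(q)$. For large $N$, Lemma~\ref{l:middle} gives for each of these finitely many choices an element $z$ of the coset with
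\[
\|z/\mu_*-P\|<\eta,\qquad\|z'-b_x\|<\eta .
\]
These are allowed middle letters. Let $\rho$ be the average of the $\rho_z$. It is supported on traces, and by convexity it satisfies the bound of Proposition~\ref{p:flat}.

\smallskip\noindent
{\bf Step 2: Mass near each target.} We claim that, for $t_0$ in the target region,
\begin{equation}\label{e:mass}
\rho(t_0+\mathcal D)\gg\tau^2\,\mathfrak S_q(t_0)/q^2 .
\end{equation}
Write $\gamma=g_1zg_2$, and condition on $g_1$ and $g_2$. Then
\[
c(\gamma)=Y(a_0+O(\eta)),\qquad c(\gamma)'=a_1x+a_2+O(\eta).
\]
Here $a_0=c(P)+O(\eta_0)$, $a_1=1+O(\eta_0)$ and $a_2=O(\eta_0)$ depend only on $g_1$ and $g_2$. For large $N$ it follows that
\[
\frac t{N_1}=\frac nX\,w\,a_0+O(\eta),\qquad\frac{t'}{N_2}=\frac nX\,w'(a_1x+a_2)+O(\eta).
\]
Set the main terms equal to $t_0/N_1$ and $t_0'/N_2$, and solve for $n/X$ and $x$. By the choice of $C_0$ and $\eta_0$, both solutions have modulus between $2/C_0$ and $C_0/2$. So a proportion $\gg\tau^2$ of the pairs $(n,x)$ give $|t-t_0|\le\tau N_1$ and $|t'-t_0'|\le\tau N_2$, for every choice of the coset. For each such pair, $\gamma A^n$ is uniform in $\Gamma/\Gamma(q)$. This proves \eqref{e:mass}.

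\smallskip\noindent
{\bf Step 3: Almost invariance.} Let $y\in\mathcal D$ and $\alpha=r+\beta\in\mathfrak M_T$. Then $ry\in\OO$, so $|\psi(\alpha y)-1|\ll\tau T$. The measure of $\mathfrak M_T$ is $\ll_T1/(N_1N_2)$. If $\tau$ is small enough and $N$ is large enough, Parseval's identity and Proposition~\ref{p:flat} give
\[
\sum_{t_0\in\OO}|\rho(t_0+y)-\rho(t_0)|^2\ll\frac{T^{-1/1500}}{N_1N_2}.
\]

\smallskip\noindent
{\bf Step 4: The exceptional set.} Restrict this sum to $\mathcal X$, where $\rho$ vanishes, and average over $y\in\mathcal D$. By Cauchy--Schwarz and \eqref{e:mass},
\[
\sum_{t_0\in\mathcal X}\mathfrak S_q(t_0)^2\ll T^{-1/1500}N_1N_2 .
\]
By Lemma~\ref{l:local}, $\sum_{\mathcal X}\mathfrak S_q^{-1}\ll N_1N_2$ for large $N$. H\"older's inequality now yields
\[
|\mathcal X|\le\Bigl(\sum_{\mathcal X}\mathfrak S_q^2\Bigr)^{1/3}\Bigl(\sum_{\mathcal X}\mathfrak S_q^{-1}\Bigr)^{2/3}\ll T^{-1/4500}N_1N_2 .
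\]
As $T$ is arbitrary, $|\mathcal X|=o(N^{1+\theta})$. The target region omits only a proportion $O(\kappa)$ of the region in the theorem, and $\kappa$ is arbitrary too.

Finally, non-hyperbolic elements have only finitely many traces. An imprimitive hyperbolic element with $|t|\le N$ is, up to sign, a power of one with trace $O(N^{1/2})$. By the prime geodesic theorem such elements have $O(N)$ traces in all, which is negligible.
\end{proof}

\section{Triangle groups and Prym curves; Proofs of Corollaries~\ref{c:triangle} and~\ref{c:prym}}\label{s:examples}

\begin{proof}[Proof of Corollary~\ref{c:triangle}]
In the normalization of \cite{CKS}, lifted to $\SL(\R)$, the group $G_n$ is generated by $-1$, by $\left(\begin{smallmatrix}-1&1\\-1&0\end{smallmatrix}\right)$, and by $A$ with $w=1+2\cos(\pi/n)$. For $n=4,5$ it lies in $\SL(\OO)$, with $F=\mathbb Q(\sqrt2)$ and $F=\mathbb Q(\sqrt5)$ respectively. It acts as the even subgroup of the reflection group of the triangle that lies above the unit circle, between the lines $\mathrm{Re}\,z=1/2$ and $\mathrm{Re}\,z=(1-w)/2$.

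Replacing $w$ by $w'$ gives a second triangle, whose angles are integer multiples of those of the first. The conformal or anticonformal map between the triangles that matches their sides extends by reflection to a modular embedding. This is the construction of Cohen and Wolfart \cite{CW}. Since $\|df\|^2$ is the Jacobian of $f$, the number $\lambda$ is the ratio of the two areas. Thus
\[
\lambda(G_4)=\frac{\pi/12}{5\pi/12}=\frac15,\qquad\lambda(G_5)=\frac{\pi/15}{7\pi/15}=\frac17 .
\]
The group of signature $(6,\infty,\infty)$ is generated, up to sign, by $\left(\begin{smallmatrix}1&0\\-1&1\end{smallmatrix}\right)$ and by $A$ with $w=2+\sqrt3$. Its triangle and the conjugate triangle have angles $(\pi/6,0,0)$ and $(5\pi/6,0,0)$, so $\lambda=1/5$.

Theorem~\ref{t:main} applies to all three groups. For the count of lengths, take $\theta=1/5$ and $N=2\cosh(\ell/2)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:prym}]
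McMullen \cite{Mc1} constructs, for every real quadratic field $F$, Prym eigenforms of genus four with a single zero whose Veech groups are non-cocompact lattices with trace field $F$. Such a group is conjugate to a subgroup of $\SL(F)$ that preserves a lattice in $F^2$, and the periods of the Prym variety give a modular embedding. M\"oller \cite{Mo} shows that $\lambda=1/7$ for these curves.

Conjugate within $\SL(F)$ so that $\infty$ is a cusp. The intersection with $\SL(\OO)$ has finite index and satisfies the hypotheses of Theorem~\ref{t:main}. A hyperbolic element of trace $t>2$ is the derivative of an affine pseudo-Anosov map whose stretch factor $x$ satisfies $x+1/x=t$.
\end{proof}

\section{Conjecture: The restriction on the Lyapunov exponent is unnecessary}\label{s:conj}

Our proof does not reach $G_6$ or the Hecke group $(2,5,\infty)$, both of which have $\lambda=1/3$. For them Proposition~\ref{p:growth} allows any $\delta<0.908$. The minor frequencies require $X\ge X_0>Y^{2-2\delta}$, while \eqref{e:length} requires $X_0^8X^4<Y^{2\delta}$. These are compatible only if $\delta>12/13$. We see no arithmetic reason for this barrier.

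\begin{Conj}
For every $\Gamma$ as in the introduction with $\lambda<1$, the conclusion of Theorem~\ref{t:main} holds for all $\theta$ with $0\le\theta\le\lambda$.
\end{Conj}

The case $\theta=0$ would describe a large family of Salem numbers among the eigenvalues of $\Gamma$. It is open even for $G_4$ and $G_5$, since our parabolic factor makes the conjugate trace large.

Our argument gives no rate for the exceptional set. One should not assume that this set is finite, since reciprocity laws can obstruct sparse families of admissible values in thin orbits; see the discussion in \cite{KZ2}.

\end{document}
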